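\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\pr}{pr}

\title[Rational curves on hyperk\"ahler manifolds]{Rational curves on projective hyperk\"ahler manifolds of arbitrary deformation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

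\begin{document}

\begin{abstract}
We prove that every projective hyperk\"ahler manifold with $b_2\ge5$ contains rational curves. More precisely, every effective divisor is $\QQ$-linearly equivalent to a nonnegative combination of uniruled divisors, and the Mori cone is the closed cone generated by rational curves. Rational curves are Zariski dense, with at most countably many exceptions, and they are dense in the Euclidean topology on a generic polarized deformation. The proof does not use any explicit model of the deformation type.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $X$, of dimension $2n$, such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. Let $q$ be its Beauville--Bogomolov form.

For projective $X$ of $K3^{[n]}$ type, Bayer, Hassett and Tschinkel \cite{BHT} showed that the Mori cone is generated by the positive cone of $q$ and by explicit classes of negative square. In every deformation type, the negative extremal rays are spanned by rational curves, by the minimal model program. That theory produces no rational curves in the interior of the positive cone. A very general polarized hyperk\"ahler manifold has Picard number one, so it has neither contractions nor fibrations. Whether it contains a single rational curve is the hyperk\"ahler case of a long-standing conjecture: every simply connected projective manifold with trivial canonical bundle should contain one.

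\subsection*{Previous results}
For K3 surfaces, existence is due to Bogomolov and Mumford, see \cite{MoMu}. Chen, Gounelas and Liedtke \cite{CGL} proved Zariski density on every projective K3 surface, and Chen and Lewis \cite{CL} proved Euclidean density on a generic one. In higher dimension the following was known.
\begin{itemize}
\item For $K3^{[n]}$ type, Charles, Mongardi and Pacienza \cite{CMP} constructed ample uniruled divisors outside finitely many components of the polarized moduli spaces. Oberdieck, Shen and Yin \cite{OSY} showed that curves of primitive class do not always suffice.
\item Mongardi and Pacienza \cite{MP} constructed ample uniruled divisors on all polarized manifolds of $K3^{[n]}$ and generalized Kummer type. They also proved generic Euclidean density for $K3^{[n]}$ type.
\item For these two types, Beri, Mongardi and Pacienza \cite{BMP} found infinitely many uniruled divisors when $X$ is not defined over $\overline\QQ$, and also in a range of cases with Picard number at least two.
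\item Bertini \cite{Ber} constructed ample uniruled divisors for some polarizations of OG10 type.
\end{itemize}
These results start from explicit curves on an explicit model and use knowledge of its monodromy group. To our knowledge the problem was open in general, and the existence of ample uniruled divisors for all polarizations was open even for the two O'Grady types.

\subsection*{New results}
In all four statements, $X$ is a projective hyperk\"ahler manifold with $b_2(X)\ge5$, of any dimension and any deformation type.

\begin{mainthm}\label{A}
Every effective divisor on $X$ has a positive multiple that is linearly equivalent to a sum of uniruled prime divisors. In particular, $X$ contains rational curves, and they cover an ample divisor.
\end{mainthm}

\begin{mainthm}\label{B}
The Mori cone of $X$ is the closed cone generated by rational curves. Equivalently, a class in $\NS(X)_\RR$ is nef if and only if it is nonnegative on every rational curve.
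\end{mainthm}

\begin{mainthm}\label{C}
\textup{(a)} Let $h$ be an ample class. For $t$ in a dense $G_\delta$ subset of the local deformation space of $(X,h)$, the union of the uniruled divisors of $X_t$ is dense in the Euclidean topology.

\textup{(b)} If $X$ is not defined over $\overline\QQ$, or if $\Bir(X)$ is infinite, then $X$ contains infinitely many uniruled prime divisors. Its rational curves are then Zariski dense.
\end{mainthm}

Theorem \ref{A} gives the codimension one case of Voisin's conjecture on algebraically coisotropic subvarieties \cite{Voi}. By the argument of \cite{CMP}, it also gives a canonical subgroup of zero-cycles, as predicted there.

\begin{mainthm}\label{D}
The image of $\CH_0(E)_\QQ\to\CH_0(X)_\QQ$ is the same for all uniruled prime divisors $E$. It equals $L\cdot\CH_1(X)_\QQ$ for every nontrivial line bundle $L$.
\end{mainthm}

We use the hyperk\"ahler SYZ theorem, stated as (F3) below. It has two independent proofs in the recent preprints \cite{EM,OAI}. For the four known deformation types it was published earlier, so our results for OG6 and OG10 do not depend on those preprints. We prove nothing for $b_2\le4$, where no example is known. Theorem \ref{C}(b) leaves out countably many manifolds, and it does not recover the cases over $\overline\QQ$ treated in \cite{CGL,BMP}.

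\subsection*{Method}
We specialize $(X,h)$ to a manifold with a large automorphism group and a Lagrangian fibration. The fibration provides one uniruled divisor. We join rational curves from the translates of this divisor into a long chain whose class is exactly proportional to $h$, and then deform the chain.

Deforming reducible curves from a Noether--Lefschetz locus goes back to \cite{MoMu}, and underlies the regeneration method of \cite{CGL,MP}. Here we know nothing about how the divisors meet. Many curves of the chain might pass through one point, and the corresponding stable maps would then have excess moduli. Two ideas resolve this. We replace stable maps by finite maps from possibly non-nodal curves of genus zero (Proposition \ref{glue}). We also use a Noetherian argument to show that the translates cannot all meet a rational curve of the ruling at a single point (Lemma \ref{two}).

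\section{Standard facts}

Write $(\,,\,)$ for the bilinear form of $q$. It has signature $(3,b_2-3)$ on $\Lambda=H^2(X,\ZZ)$, and we use it to identify $H_2(X,\QQ)$ with $H^2(X,\QQ)$. For projective $X$, let $\Pos(X)\subset\NS(X)_\RR$ be the \emph{closed} positive cone. It is self-dual, and two linearly independent elements of it have positive product. We have $\mathrm{Pic}(X)=\NS(X)$. See \cite{Huy99} for the basic theory, including (F1) and (F4).

\begin{enumerate}
\item[(F1)] The Kuranishi space $\Def(X)$ is smooth, and the period map identifies it with an open subset of the quadric $q=0$ in $\PP(\Lambda_\CC)$. An ample class $h$ stays of type $(1,1)$ exactly along a smooth hypersurface. We let $T$ be a small ball in this hypersurface and
\[
\pr\colon\cX\to T
\]
the resulting projective family, with $X_0=X$. For very general $t$ we have $\NS(X_t)_\QQ=\QQ h$.

\item[(F2)] For each deformation type with $b_2\ge5$ there is an integer $K>0$ with the following property. If $X$ is projective and $\NS(X)$ has no class with $-K\le q<0$, then the nef cone is $\Pos(X)$ and the image of $\Aut(X)$ has finite index in $O(\NS(X))$. This is the Amerik--Verbitsky bound \cite[Cor.~1.4]{AV20} combined with the Torelli theorem; see \cite{AV17} and \cite[\S2.2]{AV23}.

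\item[(F3)] A nontrivial nef line bundle $L$ with $q(L)=0$ is semiample \cite{EM,OAI}. References for the known types are listed in \cite[\S2.4]{AV23}. For projective $X$, a multiple of $L$ therefore defines a Lagrangian fibration $\varphi\colon X\to Q$. Its fibres are connected of pure dimension $n$, and $Q$ is normal and $\QQ$-factorial with Picard number one \cite{Mat}.

\item[(F4)] There is a constant $c>0$ with $\int_X c_2(X)\,\alpha^{2n-2}=c\,q(\alpha)^{n-1}$ for all $\alpha\in H^2(X,\RR)$.
\end{enumerate}

\section{Rulings}\label{s:rulings}

In this section $X$ is any projective hyperk\"ahler manifold.

For each irreducible component $V$ of the scheme of nonconstant maps $\PP^1\to X$, take the closure of the image of $V\times\PP^1$ in $X$. Let $\cZ$ be the countable set of irreducible subvarieties obtained in this way. They are proper subvarieties, because $K_X$ is trivial. Every uniruled subvariety lies in one of them. The divisors in $\cZ$ are exactly the uniruled prime divisors.

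Let $E$ be a uniruled prime divisor. Choose a resolution $\nu\colon\widetilde E\to E$ on which the maximal rationally connected quotient is a morphism $\pi\colon\widetilde E\to B$, with $B$ smooth and projective. Then $\nu^*\sigma=\pi^*\sigma_B$ for a holomorphic $2$-form $\sigma_B$. The restriction of $\sigma$ to a hypersurface has rank $2n-2$. Hence $\dim B=2n-2$, the general fibre of $\pi$ is $\PP^1$, and $\sigma_B^{n-1}\ne0$. In particular $B$ is not uniruled. Moreover, for an irreducible subvariety $W\subset\widetilde E$,
\begin{equation}\label{dom}
W\text{ dominates }B\iff \nu^*\sigma^{n-1}|_{W_{\rm reg}}\neq0 .
\end{equation}
By \eqref{dom}, $\nu$ contracts no divisor that dominates $B$. So the locus where $\nu$ is not quasi-finite does not dominate $B$.

We can therefore choose a dense open $B^\circ\subset B$ such that $\pi$ is smooth over $B^\circ$, the map $\nu$ is quasi-finite on $\pi^{-1}(B^\circ)$, and each fibre over $B^\circ$ meets the locus where $\nu$ is an isomorphism. A \emph{ruling} of $E$ is a map isomorphic to $\nu\colon\pi^{-1}(b)\to X$ with $b\in B^\circ$. Quasi-finiteness gives the following.

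\begin{lemma}\label{finite}
For $x\in X$ there are, up to isomorphism, only finitely many pairs consisting of a ruling of $E$ and a point of its source that maps to $x$. \qed
\end{lemma}

Let $r_E$ be the class of a ruling. For $\alpha\in H^2(X,\CC)$,
\[
\int_X[E]\,\alpha\,(\sigma\bar\sigma)^{n-1}=(\alpha, r_E)\int_B(\sigma_B\bar\sigma_B)^{n-1}.
\]
By the Fujiki relation, the left side is a nonzero constant times $(\alpha,[E])$. Taking $\alpha$ ample to determine the sign, we obtain
\begin{equation}\label{class}
r_E\in\QQ_{>0}\,[E].
\end{equation}

Fix a countable algebraically closed field $k\subset\CC$ over which $X$, its automorphisms, the members of $\cZ$ and all the data $(\widetilde E,\nu,\pi,B,B^\circ)$ are defined. A complex point of a $k$-variety is \emph{generic} if it lies in no proper closed subset defined over $k$. A ruling is \emph{generic} if $b$ is generic.

A generic ruling passes through generic points of $E$. Conversely, a rational curve through a generic point of $E$ lies in some $Z\in\cZ$, and necessarily $Z=E$. Its lift to $\widetilde E$ is a fibre of $\pi$, since $B$ is not uniruled. Thus the generic rulings are the normalizations of the rational curves through generic points of $E$. In particular, an automorphism $\gamma$ sends generic rulings of $E$ to generic rulings of $\gamma E$.

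\begin{lemma}\label{generic}
Let $u\colon\PP^1\to X$ be a generic ruling of $E$.
\begin{enumerate}
\item[(i)] The only member of $\cZ$ containing $u(\PP^1)$ is $E$.
\item[(ii)] Every map $\PP^1\to X$ sufficiently close to $u$ is a ruling of $E$.
\item[(iii)] If $E'\ne E$ is a uniruled prime divisor, then every point $x\in u(\PP^1)\cap E'$ lies on a generic ruling of $E'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Such a member is defined over $k$ and contains a generic point of $E$.

(ii) Let $V$ be a component of $\Hom(\PP^1,X)$ through $u$, with its reduced structure. By (i) it sweeps out $E$. Its generic members therefore map onto generic rulings, and they do so birationally because their class is $r_E$. Let $I\to B^\circ$ be the $\mathrm{PGL}_2$-bundle of parametrizations of the fibres of $\pi$. The natural map $I\to\Hom(\PP^1,X)$ is injective, and we have just shown that the closure of its image is $V$. Hence $V$ is the only component through $u$, and $I\to V$ is birational. It is an open immersion on a dense open subset that is $\mathrm{PGL}_2$-invariant and defined over $k$. This subset contains $u$.

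(iii) Lift $x$ to a point of the given fibre of $\pi$, and let $W\subset\widetilde E$ be the smallest closed subset defined over $k$ that contains this point. It is irreducible and dominates $B$. By \eqref{dom}, $\sigma^{n-1}$ is nonzero on $\nu(W)$, which is the $k$-closure of $x$. Choose any $x'\in\widetilde E'$ over $x$. Its $k$-closure $W'$ maps onto $\nu(W)$, so the pull-back of $\sigma^{n-1}$ to $W'$ is nonzero. By \eqref{dom} for $E'$, the variety $W'$ dominates $B'$. This says that the image of $x'$ in $B'$ is generic.
\end{proof}

\section{Deforming chains}

\subsection*{Ruled hypersurfaces}
Let $\cX\to T$ be as in (F1). A \emph{ruled hypersurface} is an irreducible closed analytic hypersurface $\cY\subset\cX$ that is a union of rational curves lying in fibres. It contains no fibre, since no $X_t$ is uniruled. It is therefore a Cartier divisor flat over $T$. The class of $\cY_t$ is nonzero and independent of $t$. By (F1) we conclude:
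\begin{equation}\label{spread}
\begin{gathered}
\text{for every $t\in T$, the divisor $\cY_t$ has uniruled components,}\\
\text{and its class is a positive multiple of $h$.}
\end{gathered}
\end{equation}

Let $R_d\subsetneq\cX$ be the union of all rational curves of $h$-degree at most $d$ in the fibres. Cycles with rational components form a closed subset of the Chow variety \cite[II.2]{Kol}. So $R_d$ is a closed analytic subset, by the proper mapping theorem.

Every component $\cY$ of $R_d$ of codimension one is a ruled hypersurface. Indeed, a point of $\cY$ that is on no other component lies on a rational curve of degree at most $d$ inside $\cY$, and the other points are reached by taking limits of cycles. Conversely, by Baire's theorem every ruled hypersurface is a component of some $R_d$. Hence there are only countably many ruled hypersurfaces.

\subsection*{Chains}
A \emph{chain} in a projective hyperk\"ahler manifold $X$ consists of generic rulings $u_i\colon C_i\to X$ of uniruled prime divisors $E_i$, for $1\le i\le m$, and of points $p_i^+\in C_i$ and $p_{i+1}^-\in C_{i+1}$, for $1\le i<m$, such that
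\[
u_i(p_i^+)=u_{i+1}(p_{i+1}^-).
\]
We allow $p_i^-=p_i^+$. The \emph{class} of the chain is $\sum_i r_{E_i}$.

Realize the $C_i$ as lines in $\PP^m$ in such a way that $C_{i+1}$ meets the span of $C_1,\dots,C_i$ only at the point $p_{i+1}^-=p_i^+$. Their union $C$ is a reduced connected curve of degree $m$ and arithmetic genus $0$. Its singularities are unions of coordinate axes, so the $u_i$ glue to a morphism $u\colon C\to X$. For $i<j$,
\begin{equation}\label{meet}
C_i\cap C_j\ne\emptyset\iff p_l^-=p_l^+\text{ for all $l$ with }i<l<j .
\end{equation}
The chain is \emph{admissible} if $E_i\neq E_j$ whenever $i\ne j$ and $C_i\cap C_j\neq\emptyset$.

\begin{prop}\label{glue}
Let $s\in T$. Suppose that $X_s$ carries an admissible chain whose class is proportional to $h$. Then each divisor $E_i$ of the chain is contained in a ruled hypersurface of $\cX$.
\end{prop}

\begin{proof}
\emph{Step 1: a lower bound.} As in \cite{Ran,CMP}, we gain one dimension by working over the full Kuranishi space.

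Let $G=\mathrm{PGL}_{m+1}$, and let $H$ be the closure of the set of rational normal curves in the Hilbert scheme of $\PP^m$. It is irreducible of dimension $\dim G-3$. We have $C\in H$. Indeed, by induction $C_1\cup\dots\cup C_{m-1}$ is a limit of rational normal curves of degree $m-1$ in its span. Hence $C$ is a limit of nodal unions of such a curve and a line, and these unions belong to $H$. All curves of $H$ near $C$ are reduced and connected, span $\PP^m$, and have rational components.

Let $M$ be the analytic space of triples $(C',t,u')$, where $C'\in H$, $t\in\Def(X)$ and $u'\colon C'\to X_t$. We work near $(C,s,u)$. The deformations of $u$ relative to $H\times\Def(X)$ have tangent space $H^0(C,u^*T_{X_s})$ and obstructions in $H^1(C,u^*T_{X_s})$. This requires only flatness of the source and smoothness of the target; see \cite[I.2.17, II.1.7]{Kol}. Since $\chi(C,u^*T_{X_s})=2n$, every local component of $M$ has dimension at least
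\[
(\dim G-3)+(\dim T+1)+2n .
\]
The class $u'_*[C']$ is algebraic on $X_t$ and is a nonzero multiple of $h$. Hence $t\in T$ at all nearby points of $M$. Let $U$ be the universal curve over $M_{\rm red}$. We obtain an evaluation map $\mathrm{ev}\colon U\to\cX$, and every local component of $U$ has dimension at least
\begin{equation}\label{lower}
\dim G+\dim\cX-1 .
\end{equation}
As $u^*h$ is ample on $C$, the nearby maps $u'$ contract no component. So the image of $\mathrm{ev}$ lies in $R_d$, where $d=\deg u^*h$.

\emph{Step 2: if $(C',s,u')\in M$ is near $(C,s,u)$, then $C'$ is a union of $m$ lines.} The fibre $M_s$ is algebraic, and being a union of lines is a closed condition. It therefore suffices to treat the general member of a family over a smooth connected curve passing through $(C,s,u)$. After a finite base change, each irreducible component $S$ of the total space of the family has irreducible general fibre. All fibres of $S$ are then connected.

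The general fibres of $S$ map onto rational curves. Since $\cZ$ is countable, the image of $S$ lies in some $Z\in\cZ$. If $C_i\subset S$, then $Z=E_i$ by Lemma \ref{generic}(i). If $S$ contained more than one $C_i$, it would contain two that meet, and this contradicts admissibility. Every $C_i$ lies in some $S$, so there are at least $m$ surfaces $S$. The general curve of the family thus has at least $m$ components. It has degree $m$, so it is a union of $m$ lines.

\emph{Step 3: an upper bound.} Let $c\in C_i$ be a smooth point of $C$. We claim that near $(C,s,u,c)$ the fibre $\mathrm{ev}^{-1}(u(c))$ lies in finitely many $G$-orbits.

Let $(C',s,u',c')$ be a nearby point of this fibre. By Step 2, $C'=\bigcup C'_j$ with $C'_j$ a line close to $C_j$, and $c'\in C_i'$. By Lemma \ref{generic}(ii), $u'|_{C'_j}$ is a ruling of $E_j$. If $C'_j$ meets $C'_l$ and $j\neq l$, then $C_j$ meets $C_l$, so $E_j\ne E_l$. In that case $u(C_l)\not\subset E_j$ by Lemma \ref{generic}(i), and hence $u'(C'_l)\not\subset E_j$.

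By Lemma \ref{finite} there are finitely many possibilities for the pointed ruling $(C'_i,u',c')$. Now add the other lines one at a time, each meeting an earlier one. Suppose that $C'_j$ meets a line $C'_l$ whose ruling is already determined. The point of attachment lies in the finite set $(u'|_{C'_l})^{-1}(E_j)$. Once it is chosen, Lemma \ref{finite} leaves finitely many possibilities for the pointed ruling on $C'_j$.

So there are finitely many possibilities for all the rulings and attaching points. Since $C'$ spans $\PP^m$, each new line meets the span of the earlier ones in just one point. Two configurations with the same data therefore differ by an element of $G$. This proves the claim.

\emph{Step 4.} By semicontinuity, the fibres of $\mathrm{ev}$ near $(C,s,u,c)$ have dimension at most $\dim G$. By \eqref{lower}, $\mathrm{ev}$ has rank at least $\dim\cX-1$ at smooth points of $U$ arbitrarily close to this point. Hence $u(c)$ lies on a component $\cY$ of $R_d$ of codimension one, which is a ruled hypersurface.

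Choose $c$ so that $u(c)$ is a generic point of $E_i$. A component of $\cY_s$ through $u(c)$ belongs to $\cZ$, so it equals $E_i$.
\end{proof}

\section{Chains with prescribed class}

Call a projective hyperk\"ahler manifold $X$, of Picard number $\rho$, \emph{rich} if:
\begin{itemize}
\item its nef cone is $\Pos(X)$;
\item the image of $\Aut(X)$ has finite index in $O(\NS(X))$;
\item either $\rho\ge3$, or $\rho=2$ and $\NS(X)$ has no nonzero isotropic vector.
\end{itemize}
On a rich manifold every effective divisor has class in $\Pos(X)$, by self-duality.

An automorphism $g$ is \emph{loxodromic} if it has eigenvectors $e_\pm$ on the boundary of $\Pos(X)$ with eigenvalues $\lambda^{\pm1}$, where $\lambda>1$. For rich $X$, the group $\Aut(X)$ acts with finite covolume on the hyperbolic space attached to $\NS(X)$. Hence the attracting rays $\RR_{>0}e_+$ of loxodromic automorphisms are dense among the boundary rays of $\Pos(X)$. For $\rho=2$ this is the solvability of Pell's equation.

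The rays of $e_\pm$ are irrational, because a rational eigenvalue of an integral isometry is $\pm1$. So every nonzero rational class $x\in\Pos(X)$ has $(x,e_\pm)>0$. It follows that
\begin{equation}\label{lox}
\begin{gathered}
\lambda^{-j}g^jx\text{ tends to a positive multiple of }e_+\text{ as }j\to+\infty,\\
\text{and the classes $g^jx$, $j\in\ZZ$, are pairwise non-proportional.}
\end{gathered}
\end{equation}

\begin{lemma}\label{two}
Let $E$ be a uniruled prime divisor on a rich manifold $X$. There are uniruled prime divisors $F,F'\ne E$, possibly equal to each other, with $(E,F)>0$, $(E,F')>0$ and the following property. For every generic ruling $u$ of $E$ and every $p\in u^{-1}(F)$, there is a point $p'\in u^{-1}(F')$ with $p'\neq p$.
\end{lemma}

\begin{proof}
Let $g$ be loxodromic and put $F_j=g^j(E)$. By \eqref{lox} and \eqref{class}, we have $F_j\neq E$ and $(E,F_j)>0$ for $j\ge1$, and $(F_j,r_E)\to\infty$ as $j\to+\infty$. For $J\in\ZZ$ consider the algebraic ideal sheaf
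\[
\cI_J=\sum_{j\ge J}\mathcal O_X(-F_j)\subset\mathcal O_X .
\]
The increasing sequence $\cI_0\subset\cI_{-1}\subset\cI_{-2}\subset\cdots$ stabilizes, because $X$ is Noetherian. Since $g$ carries $\cI_J$ to $\cI_{J+1}$, all the $\cI_J$ are equal.

Fix a generic ruling $u\colon\PP^1\to X$ of $E$. Its image lies in no $F_j$ with $j\ge1$. So for each $p\in\PP^1$ the number
\[
\min_{j\ge J}\ \mathrm{ord}_p(u^*F_j),
\]
which is the order of $\cI_J$ along $u$ at $p$, is finite and independent of $J\ge1$. If $\bigcup_{j\ge1}u^{-1}(F_j)$ were a single point $p$, we would have $\mathrm{ord}_p(u^*F_j)=(F_j,r_E)\to\infty$. This is a contradiction.

If some $u^{-1}(F_j)$ has at least two points, take $F=F'=F_j$. Otherwise two of these sets are different singletons, and we take the two corresponding divisors. In either case the required property is a constructible condition on $b\in B^\circ$, defined over $k$. It holds for one generic ruling, so it holds for all of them.
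\end{proof}

\begin{prop}\label{chain}
Let $X$ be rich, let $h$ be an ample class, and let $E$ be a uniruled prime divisor. There is an admissible chain, of class proportional to $h$, in which $E$ occurs.
\end{prop}

\begin{proof}
Take $F,F'$ from Lemma \ref{two} and put $\beta=r_F+r_E+r_{F'}$. Choose loxodromic automorphisms $g_1,\dots,g_\rho$ whose attracting vectors form a basis of $\NS(X)_\RR$ and span a cone with $h$ in its interior.

Put $\gamma_0=\mathrm{id}$ and let $\gamma_0'$ be a power of $g_1$. For $1\le i\le\rho$, let $\gamma_i$ and $\gamma'_i$ be powers of $g_i$. By \eqref{lox}, we can choose the exponents one after another, each sufficiently large, so that the following hold.
\begin{enumerate}
\item[(a)] If $\gamma,\delta$ are two different members of the list $\gamma_0,\gamma_0',\dots,\gamma_\rho,\gamma_\rho'$, then none of the classes of $\gamma F,\gamma E,\gamma F'$ is proportional to any of the classes of $\delta F,\delta E,\delta F'$.
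\item[(b)] Put $v_i=\gamma_i\beta+\gamma_i'\beta$. Then $v_1,\dots,v_\rho$ form a basis and span a cone with $h$ in its interior.
\end{enumerate}
For small rational $\varepsilon>0$, the class $h-\varepsilon v_0$ is also in the interior of this cone. So there are positive integers $a_0,\dots,a_\rho$ such that $\sum a_iv_i$ is proportional to $h$.

Form the word in which the pair of letters $\gamma_0,\gamma_0'$ is repeated $a_0$ times, then the pair $\gamma_1,\gamma_1'$ is repeated $a_1$ times, and so on. Consecutive letters are different. Replace each letter $\gamma$ by the triple of divisors $\gamma F,\gamma E,\gamma F'$. This gives a sequence $E_1,\dots,E_m$ that contains $E$ and satisfies $\sum r_{E_i}=\sum a_iv_i$. By Lemma \ref{two} and (a), consecutive divisors are distinct and have positive product.

We build the chain by induction, starting from any generic ruling of $E_1$. Given $u_i$, there is a point $p_i^+\in u_i^{-1}(E_{i+1})$, because $(E_{i+1},r_{E_i})>0$. If $E_i$ is the middle term of a triple, Lemma \ref{two} allows us to take $p_i^+\neq p_i^-$. Lemma \ref{generic}(iii) then provides a generic ruling $u_{i+1}$ of $E_{i+1}$ and a point $p_{i+1}^-$ mapping to $u_i(p_i^+)$.

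Suppose that $C_i$ meets $C_j$, with $i<j$. By \eqref{meet}, no middle term lies strictly between $i$ and $j$. So the two terms are either adjacent in one triple or belong to consecutive triples. In both cases $E_i\ne E_j$, so the chain is admissible.
\end{proof}

\section{The first uniruled divisor}

The next proof combines the Hamiltonian vector fields used by Hwang and Oguiso \cite{HO} with the relation between $c_2$ and the discriminant studied by Sawon \cite{Saw}. It does not require a smooth base.

\begin{prop}\label{seed}
Let $\varphi\colon X\to Q$ be a Lagrangian fibration of a projective hyperk\"ahler manifold. Then $X$ contains a uniruled prime divisor that does not dominate $Q$.
\end{prop}

\begin{proof}
Suppose not. Let $A$ be very ample on $Q$, put $L=\varphi^*A$, and let $\omega$ be ample on $X$. Let $\Gamma\subset Q_{\rm reg}$ be a very general complete intersection curve of $n-1$ members of $|A|$. By Bertini's theorem, $\Gamma$ and $Y=\varphi^{-1}(\Gamma)$ are smooth. The normal bundle of $Y$ is $N=L|_Y^{\oplus(n-1)}$, and $K_Y=(n-1)L|_Y$. Write $\psi\colon Y\to\Gamma$ for the induced map.

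\emph{No component of a fibre of $\psi$ is uniruled.} For $Z\in\cZ$, let $Z'\subset Z$ be the closed set where the fibres of $Z\to Q$ have local dimension at least $n$. Then $\dim\varphi(Z')\le\dim Z'-n$. If $\dim Z'=2n-1$, then $Z=Z'$ is a uniruled divisor that does not dominate $Q$, which we have excluded. So $\dim\varphi(Z')\le n-2$, and $\Gamma$ avoids all the sets $\varphi(Z')$. A uniruled component of a fibre of $\psi$ would lie in some $Z'$, which is impossible.

\emph{The reduced fibres of $\psi$ are smooth.} Let $F$ be a component of a fibre. On $Y$ we have $F^2\cdot\omega^{n-1}\le0$. Since the fibre is connected, equality holds only if $F$ is its whole support. Let $F^\nu$ be the normalization and $\mathfrak c\ge0$ its conductor divisor. Adjunction gives
\[
K_{F^\nu}\cdot\omega^{n-1}=F^2\cdot\omega^{n-1}-\mathfrak c\cdot\omega^{n-1}\le0 .
\]
If this number were negative, $F$ would be uniruled by Miyaoka--Mori \cite{MiMo}. Hence the fibre is $m_FF$ for some $m_F\geq 1$, and $F$ is regular in codimension one.

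Near $\psi(F)$, choose $n-1$ local equations of $\Gamma$ in $Q$. Their pull-backs to $X$ have independent differentials along $Y$. Their Hamiltonian vector fields are therefore independent along $Y$. These fields are tangent to the fibres of $\varphi$, because the general fibre is Lagrangian. Their flows preserve $F$ and its singular locus. The singular locus is thus either empty or of dimension at least $n-1$, and so it is empty.

\emph{The contradiction.} In suitable local coordinates $\psi$ is now a power of a coordinate function. So $d\psi$ is a surjection from $T_Y$ onto the line bundle
\[
P=\psi^*T_\Gamma\Big(-\sum_F(m_F-1)F\Big).
\]
Its kernel $V$ is a vector bundle of rank $n$. The form $\sigma$ identifies $N^*$ with the subbundle of $V$ spanned by the Hamiltonian fields above. Thus $T_X|_Y$ has a filtration by subbundles with quotients
\[
N^*,\qquad V/N^*,\qquad P,\qquad N .
\]
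Each quotient is a sum of line bundles whose first Chern classes are rational multiples of the class of a fibre of $\psi$. For the line bundle $V/N^*$ this follows from $c_1(X)=0$. The class of a fibre has square zero, so $c_2(X)|_Y=0$ in $H^4(Y,\QQ)$.

On the other hand, $q(L)=0$. Applying (F4) to $\omega+xL$ and comparing coefficients of $x^{n-1}$ shows that $\int_Xc_2(X)L^{n-1}\omega^{n-1}$ is a positive multiple of $(L,\omega)^{n-1}>0$. This is a contradiction.
\end{proof}

\section{Rich fibres are dense}

From now on $b_2(X)\ge5$. Fix an ample class $h\in\Lambda$ and the family $\cX\to T$ of (F1). As in \cite{AV17}, we produce automorphisms by avoiding short negative vectors. Here the Picard lattice must also contain the given class $h$.

Let $\Lambda_0=h^\perp$, a lattice of signature $(2,b_2-3)$. Let $K$ be as in (F2), and choose a prime
\[
\ell\equiv-1\pmod{8\cdot K!\cdot q(h)\cdot|\det\Lambda_0|}.
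\]
By quadratic reciprocity, the numbers $1,\dots,K$, $q(h)$ and $|\det\Lambda_0|$ are nonzero squares modulo $\ell$, while $-1$ is not a square.

The nondegenerate quadratic space $\Lambda_0/\ell\Lambda_0$ contains a totally isotropic plane $\Pi$. This is automatic in rank at least $5$. In rank $4$ the signature is $(2,2)$, so $\det\Lambda_0$ is positive. It is therefore a square modulo $\ell$, and the space is split.

\begin{lemma}\label{noshort}
Let $x_1,\dots,x_r\in\Lambda$ reduce modulo $\ell$ to independent vectors of $\Pi$. Then the saturation $N$ of $\langle h,x_1,\dots,x_r\rangle$ has no vector with $-K\le q<0$.
\end{lemma}

\begin{proof}
The vectors $h,x_1,\dots,x_r$ are independent modulo $\ell$, so they span the reduction of $N$. For $x\in N$ we thus have $q(x)\equiv a^2q(h)$ for some integer $a$, and this is a square modulo $\ell$. None of $-1,\dots,-K$ is a square modulo $\ell$.
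\end{proof}

\begin{prop}\label{dense}
The set of $s\in T$ such that $X_s$ is rich, has Picard number $3$ and admits a Lagrangian fibration is dense in $T$.
\end{prop}

\begin{proof}
Let $t\in T$. The space $H^{1,1}(X_t,\RR)$ has signature $(1,b_2-3)$, with $b_2-3\ge2$. Choose $e_0,w_0$ in it such that $q(e_0)=0$ and $h,e_0,w_0$ are independent.

By Meyer's theorem the quadric $q=0$ in $\PP(\Lambda_\QQ)$ has a rational point. It is therefore a rational variety and satisfies weak approximation. By Hensel's lemma, a point of $\PP(\Pi)$ lifts to a $\QQ_\ell$-point of the quadric. So there is a primitive isotropic vector $e\in\Lambda$ that reduces into $\Pi$ and whose line is as close as we like to $\RR e_0$. Choose $w\in\Lambda$, with line close to $\RR w_0$, such that $e,w$ reduce to a basis of $\Pi$.

Let $N$ be the saturation of $\langle h,e,w\rangle$. It has signature $(1,2)$, and $N_\RR$ is close to $\langle h,e_0,w_0\rangle$. Project the positive plane $\langle\mathrm{Re}\,\sigma_t,\mathrm{Im}\,\sigma_t\rangle$ orthogonally to $N_\RR^\perp$. This gives a point of $T$ close to $t$ whose period is orthogonal to $N$. For a very general such point $s$ we have $\NS(X_s)=N$.

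By Lemma \ref{noshort} and (F2), $X_s$ is rich. One of $\pm e$ is nef, so (F3) gives a Lagrangian fibration.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{A}]
\emph{Ample classes.} Let $h$ be ample and take $s\in T$ as in Proposition \ref{dense}. By Proposition \ref{seed}, $X_s$ contains a uniruled prime divisor. By Proposition \ref{chain}, it carries an admissible chain of class proportional to $h$. By Proposition \ref{glue}, $\cX$ contains a ruled hypersurface $\cY$. By \eqref{spread}, the divisor $\cY_0\subset X$ has uniruled components, and its class is a positive multiple of $h$.

\emph{Big classes.} Let $\mathcal K\subset\NS(X)_\RR$ be the convex cone generated by the uniruled prime divisors. Birational hyperk\"ahler manifolds are isomorphic in codimension one. So by the ample case, $\mathcal K$ contains the ample cones of all hyperk\"ahler birational models of $X$. Their union is dense in the movable cone \cite{HT}, \cite[\S6]{Mar}.

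Every pseudo-effective class is the sum of a class in the closed movable cone and a nonnegative combination of prime divisors of negative square. Prime divisors of negative square are uniruled. For both facts see \cite[\S4]{Bou}. Hence the closure of $\mathcal K$ is the pseudo-effective cone. Being convex, $\mathcal K$ contains the interior of its closure, which is the big cone. Finally, a rational point of $\mathcal K$ is a nonnegative rational combination of the generators.

\emph{Effective divisors.} It suffices to treat a prime divisor $F$. If $q(F)>0$ then $F$ is big, and if $q(F)<0$ then $F$ is uniruled. So assume $q(F)=0$.

Distinct prime divisors have nonnegative product, so $(F,E)\ge0$ for every prime divisor $E$. By \eqref{class}, the minimal model program for $(X,\varepsilon F)$ contracts no divisor. It consists of flops between projective hyperk\"ahler manifolds, and it terminates \cite{MZ}. We may therefore assume that $F$ is nef.

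Let $\varphi\colon X\to Q$ be the fibration given by (F3), and let $E$ be the divisor given by Proposition \ref{seed}. Then $\Delta=\varphi(E)$ is a prime divisor, and the class of $\varphi^*\Delta$ is a positive multiple of $[F]$. Each component $E'$ of $\varphi^*\Delta$ has $(E',F)=0$. Hence either $q(E')<0$, and $E'$ is uniruled, or $[E']$ is proportional to $[F]$. In the second case $E'$ is numerically trivial on the connected fibres of $\varphi$. It then equals $\varphi^{-1}(\Delta)$, so $E'=E$. Thus all components of $\varphi^*\Delta$ are uniruled.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\alpha\in\NS(X)_\RR$ be nonnegative on all rational curves. By \eqref{class}, $(\alpha,E)\ge0$ for every uniruled prime divisor $E$. Classes in the interior of $\Pos(X)$ are big, so Theorem \ref{A} shows that $\alpha$ pairs nonnegatively with $\Pos(X)$. By self-duality, $\alpha\in\Pos(X)$. A class in the closed positive cone that is nonnegative on all rational curves is nef, by Huybrechts \cite[\S3]{Huy03}. The statement on the Mori cone follows by duality.
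\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(a)]
Let $s$ be as in Proposition \ref{dense}. By Amerik and Verbitsky \cite[\S1.2, \S2.3 and Theorem A]{AV23}, $X_s$ has a parabolic automorphism that preserves each fibre of the Lagrangian fibration and has dense orbits in almost all fibres. By Theorem \ref{A}, $X_s$ contains an ample divisor with uniruled components. This divisor meets every fibre, so the union of its translates is dense in $X_s$. By Propositions \ref{chain} and \ref{glue}, every component of every translate lies in a ruled hypersurface.

Let $U\subset\cX$ be open, and put $O_U=\bigcup_\cY\pr(\cY\cap U)$, where $\cY$ runs over the ruled hypersurfaces. The set $O_U$ is open, since each $\cY\to T$ is flat. It contains every $s\in\pr(U)$ as above, so it is dense in $\pr(U)$. Hence $O_U\cup(T\setminus\overline{\pr(U)})$ is open and dense in $T$. The intersection of these sets, over a countable base of open sets $U$, is the required dense $G_\delta$.
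\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(b)]
Suppose that $X$ has only finitely many uniruled prime divisors $E_1,\dots,E_r$. The group $\Bir(X)$ permutes them. By Theorem \ref{A}, a subgroup of finite index then fixes an ample class, so $\Bir(X)$ is finite. We assume that $X$ is not defined over $\overline\QQ$ and derive a contradiction.

Spread out $(X,h,E_1,\dots,E_r)$ over a smooth irreducible $\overline\QQ$-variety $S$, so that $X$ is the fibre over a $\overline\QQ$-generic point. After shrinking $S$, each $E_i$ extends to a flat family of prime divisors $E_{i,z}$. The fibre over any $\overline\QQ$-generic point $z$ is conjugate to $X$ under $\Aut(\CC)$. Its uniruled prime divisors are therefore exactly the $E_{i,z}$.

The local classifying map from $S$ to $T$ is nonconstant. Otherwise $X$ would be isomorphic to the fibre over a nearby $\overline\QQ$-point. Choose a disc $\mathbb D\subset S(\CC)$ through the point of $X$ on which the classifying map $\iota\colon\mathbb D\to T$ is nonconstant. All but countably many points of $\mathbb D$ are $\overline\QQ$-generic. By flatness, every ruled hypersurface $\cY$ then satisfies $\mathrm{Supp}\,\cY_{\iota(z)}\subset\bigcup_iE_{i,z}$ for \emph{all} $z\in\mathbb D$. Let $N_0\subset\Lambda_\QQ$ be the space of classes that have type $(1,1)$ along all of $\mathbb D$. We have shown:
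\begin{equation}\label{trap}
\text{every component of every $\cY_{\iota(z)}$ has class in $N_0$.}
\end{equation}

Consider the set of $x\in\Lambda_0\otimes\RR$ such that the holomorphic function $z\mapsto(x,\sigma_{\iota(z)})$ has a zero on $\mathbb D$ but is not identically zero. It is an open cone, by Hurwitz's theorem. It is nonempty, because $h^\perp\cap H^{1,1}(X_{\iota(z)},\RR)$ varies with $z$. It therefore contains lattice vectors in every residue class modulo $\ell^2$. Choose $x\in\Lambda_0$ in this cone such that $x$ reduces to a nonzero vector of $\Pi$ and $q(x)\not\equiv0\pmod{\ell^2}$. Then $x\notin N_0$, and $x$ has type $(1,1)$ at some point $t_1\in\iota(\mathbb D)$.

The saturation $N$ of $\langle h,x\rangle$ has signature $(1,1)$. It has no nonzero isotropic vector, since $q(h)q(x)$ has $\ell$-adic valuation $1$. Let $T_x\subset T$ be a connected neighbourhood of $t_1$ in the smooth hypersurface where $x$ has type $(1,1)$. For very general $s\in T_x$ we have $\NS(X_s)=N$. Then $X_s$ is rich, by Lemma \ref{noshort} and (F2). By Theorem \ref{A}, $X_s$ contains a uniruled prime divisor $E$ whose class is not proportional to $h$. By Propositions \ref{chain} and \ref{glue}, $E$ lies in a ruled hypersurface $\cY$.

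There are countably many ruled hypersurfaces. Their relative Hilbert schemes over $T_x$ have countably many components, each proper over $T_x$. We may choose $s$ outside the images of those components that do not surject onto $T_x$. Then $E$ specializes to an effective divisor of class $[E]$ supported on $\cY_{t_1}$. By \eqref{trap}, $[E]\in N_0$. Since $h$ and $[E]$ span $N_\QQ$, we get $x\in N_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $S_E$ be the image of $\CH_0(E)_\QQ$. Each point $x\in E$ lies on a limit $R_x$ of rulings. This is a connected cycle of class $r_E$ with rational components, so all its points are rationally equivalent in $X$. If $(E,E')>0$, then $R_x$ meets $E'$. Hence $S_E\subset S_{E'}$, and by symmetry $S_E=S_{E'}$.

By Theorem \ref{A}, any two uniruled prime divisors are components of one ample divisor $A$ with uniruled components. We cannot write $A=A'+A''$ with $A',A''$ nonzero, effective and orthogonal. Indeed, both would have positive square, contrary to the Hodge index theorem. So the components of $A$ are connected by the relation $(E,E')>0$, and $S_E$ does not depend on $E$.

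Any line bundle $L$ is a rational combination of uniruled prime divisors. This gives $L\cdot\CH_1(X)_\QQ\subset S_E$. If $L$ is nontrivial, choose $E$ with $(L,r_E)\ne0$. For every $x\in E$ we have $L\cdot R_x=(L,r_E)\,[x]$ in $\CH_0(X)$, which gives the reverse inclusion.
\end{proof}

\end{document}
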